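\documentclass[a4paper,11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\DeclareMathOperator{\bw}{bw}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}

\title{Trade-off between time and approximation for bandwidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Up to a factor four, the \emph{bandwidth} of a graph is the least product of bag size and spread over its path decompositions. We determine how well it can be approximated in terms of the optimum $b$, up to a logarithmic factor in the exponent.
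\begin{itemize}
\item For every graph, a layout of bandwidth $2^{O(\sqrt b\log b)}$ can be found in randomised polynomial time. The previous bounds were $2^{O(b\log b)}$ for trees and, in FPT time, doubly exponential for general graphs.
\item Under the Exponential Time Hypothesis (ETH), no FPT algorithm achieves bandwidth $2^{o(\sqrt b)}$, even on trees. This gives a negative answer to a question of Dregi and Lokshtanov, who asked whether $b^{O(1)}$ is possible.
\item More generally, bandwidth $b^{O(p)}$ can be achieved in time $2^{b^{O(1)}}n^{O(1+b/p^2)}$, whereas bandwidth $2^p$ requires time $n^{\Omega(b/p^2)}$ under ETH.
\end{itemize}
\end{abstract}

\section{Introduction}
The \emph{spread} of a vertex in a tree decomposition counts the bags in which it lies. Wood~\cite{Wood} proved that width $O(\tw(G))$ is compatible with spread $\deg(v)+1$ at every vertex $v$. Bodlaender, Groenland, Norin and Rahman~\cite{BGNR} showed that $3\tw(G)$ is the threshold above which spread $O(\deg(v)+1)$ is always attainable, and noted that their construction is algorithmic. A decomposition of width $w$ and spread $s$ forces maximum degree at most $ws$. So whenever such a tree decomposition exists, one with width and spread polynomial in $ws$ can be found in polynomial time.

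We study the same task for path decompositions, where spread is also known as \emph{persistence}~\cite{DM}. Here it is a classical problem. A \emph{layout} of a graph $G$ is an injection $\pi:V(G)\to\Z$. Its \emph{bandwidth} is the maximum of $|\pi(u)-\pi(v)|$ over all edges $uv$, and $\bw(G)$ is the least bandwidth of a layout.

\begin{observation}[Folklore]\label{obs:spread}
If $G$ has a path decomposition of width $w$ and spread $s$, then $\bw(G)\leq (w+1)s$. If $\bw(G)\leq b$ with $b\geq 1$, then $G$ has a path decomposition of width less than $2b$ and spread at most $2$.
\end{observation}
For the first part, sort the vertices by their first bag. For the second, cut the layout into blocks of $b$ positions and let each bag consist of two consecutive blocks.

Saxe~\cite{Saxe} showed that $\bw(G)\leq b$ can be decided in time $2^{O(b)}n^{b+1}$. Dregi and Lokshtanov~\cite{DL} proved that under ETH the exponent cannot be lowered to $o(b)$. They also gave a polynomial-time algorithm that finds a layout of bandwidth $b^{O(b)}$ for any tree of bandwidth $b$, and asked the following.

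\begin{problem}[\cite{DL}]\label{prob}
Can the bandwidth $b$ of a tree be approximated within a ratio polynomial in $b$, either in polynomial time or in time $f(b)n^{O(1)}$?
\end{problem}

For general graphs, an FPT-approximation was found only recently, by Chudnovsky, Lokshtanov and Nevo~\cite{CLN}. Its guarantee is doubly exponential in $b$. Our first result improves both guarantees.

\begin{theorem}\label{thm:upper}
There is a deterministic algorithm which, given an $n$-vertex graph $G$ and integers $b\geq2$ and $1\leq p\leq b$, runs in time $2^{b^{O(1)}}n^{O(1+b/p^2)}$ and either finds a layout of bandwidth $b^{O(p)}$ or correctly reports that $\bw(G)>b$.
\end{theorem}

Our second result shows that the exponent $b/p^2$ is the right one, up to a factor $\log b$ in $p$.

\begin{theorem}\label{thm:lower}
Assume ETH. There is a constant $\eps>0$ such that for all fixed positive integers $b,p$ with $\log b\leq p\leq\sqrt{\eps b}$, no algorithm running in time $O(n^{\eps b/p^2})$ distinguishes $n$-vertex trees of bandwidth at most $b$ from those of bandwidth more than $2^p$.
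\end{theorem}

In particular, a ratio polynomial in $b$ requires time $n^{\Omega(b/\log^2b)}$, which is almost the cost of computing the bandwidth exactly. So under ETH both parts of Problem~\ref{prob} have a negative answer. Taking $p$ of order $\sqrt b$ locates the limit of efficient approximation.

\begin{corollary}\label{cor}
For graphs of bandwidth $b\geq2$, a layout of bandwidth $2^{O(\sqrt b\log b)}$ can be found in randomised polynomial time, and deterministically in time $2^{b^{O(1)}}n^{O(1)}$. Under ETH, no algorithm with running time $f(b)n^{O(1)}$ achieves bandwidth $2^{o(\sqrt b)}$, even on trees.
\end{corollary}

Our reduction is deterministic, so the lower bounds extend to randomised algorithms under the randomised version of ETH.

\paragraph*{Related work: hardness, obstructions and domino treewidth.}
\textsc{Bandwidth} parameterised by $b$ is XNLP-complete~\cite{BGNS}, and so is the problem of finding a path decomposition of given width and spread~\cite{BGNR}. In terms of $n$, Feige~\cite{Feige} gave a randomised polynomial-time algorithm with approximation ratio $(\log n)^{O(1)}$. This does not conflict with Theorem~\ref{thm:lower}, in which $b$ is fixed and $n$ grows. Dubey, Feige and Unger~\cite{DFU} proved that every constant ratio is NP-hard to achieve, already on caterpillars. Caterpillars do admit a ratio polynomial in $b$~\cite{DL}.

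Chung and Seymour~\cite{CS} forced large bandwidth by attaching paths of very different lengths, which must pile up in every layout. We use this mechanism, which also appears in~\cite{DL,DFU}. The algorithm of~\cite{CLN} moreover certifies a negative answer by a subtree of large bandwidth. Ours gives no such certificate.

For tree decompositions of spread two, called \emph{domino} tree decompositions, we refer to~\cite{BGJ} for the complexity and to~\cite{DKKW} for tight bounds on the width.

\section{Preliminaries}
We write $[k]=\{1,\dots,k\}$, and logarithms are in base two unless indicated. For real $R\geq0$, let $B(v,R)$ be the set of vertices at distance at most $R$ from $v$. A function on $V(G)$ is \emph{$K$-Lipschitz} if it changes by at most $K$ along each edge. In a connected $n$-vertex graph, $|B(v,R)|\geq\min\{n,R\}$. If $\bw(G)\leq b$, then
\begin{equation}\label{eq:growth}
|B(v,R)|\leq 2bR+1\qquad\text{for all $v$ and $R$.}
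\end{equation}

\begin{lemma}\label{lem:packing}
Let $G$ be connected and satisfy \eqref{eq:growth}, and let $1\leq s\leq R$. A subset of $B(v,R)$ with pairwise distances more than $s$ has at most $8bR/s$ elements.
\end{lemma}
\begin{proof}
We may assume there are at least two elements. The balls of radius $s/2$ around them are disjoint and have at least $s/2$ vertices each. They lie in $B(v,3R/2)$, which has at most $4bR$ vertices.
\end{proof}

Sorting the vertices by their values gives the following.

\begin{observation}\label{obs:sort}
A $K$-Lipschitz function $V(G)\to\Z$ that takes each value at most $M$ times yields a layout of bandwidth at most $(K+1)M$.
\end{observation}

We use ETH only through the following consequence.

\begin{theorem}[Impagliazzo, Paturi and Zane~\cite{IPZ}]\label{thm:eth}
Under ETH, there is a constant $\delta>0$ such that $3$-colourability of $m$-vertex graphs cannot be decided in time $O(2^{\delta m})$.
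\end{theorem}

\section{Building layouts from cones}
This section proves Theorem~\ref{thm:upper}. Saxe's algorithm~\cite{Saxe} sweeps a layout from left to right and remembers the last $b$ vertices, which costs $b\log n$ bits. We also use such a sweep, but we apply it to balls, in $2p$ rounds. A ball that was handled in an earlier round is treated as a single object, so the sweep needs precision only near balls that are still unsolved. We will see that it has to follow only $O(b/p)$ of those places at a time, at a cost of about $(\log n)/p$ bits each. Each round loses a factor $b^{O(1)}$ in the bandwidth.

We may assume that $G$ is connected. We may also assume \eqref{eq:growth}, since otherwise we report $\bw(G)>b$. Let $\beta$ be the power of two with $100b\leq\beta<200b$, and set
\[
k=\lceil b/p\rceil,\qquad Q=\lceil(2n)^{1/p}\rceil .
\]
A \emph{pair} $(x,r)$ consists of a vertex $x$ and a power of two $r$ with $1\leq r<2n$. A \emph{$K$-cone} for $(x,r)$ is a $K$-Lipschitz function $g:V(G)\to\{0,\dots,3r\}$ such that
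\begin{itemize}
\item $g\leq r$ on $B(x,r)$, and $g=3r$ outside $B(x,\beta r)$;
\item each value less than $3r$ is taken at most $K$ times.
\end{itemize}
For $r\geq n$, a $K$-cone gives a layout of bandwidth at most $(K+1)K$ by Observation~\ref{obs:sort}. For $r\leq\beta^7$, the function that equals $0$ on $B(x,r)$ and $3r$ elsewhere is a $\beta^8$-cone. The algorithm starts with these cones.

\subsection{One round}
Suppose that at the start of a round we have $K$-cones for some pairs. Call the remaining pairs \emph{open}. We try to construct a cone for each open pair, using only the cones available at the start of the round. Fix an open pair $(x,r)$, so $r>\beta^7$.

We first cover $G$ by balls whose radii shrink near open pairs, in the manner of a Whitney decomposition. Define
\[
\sigma(v)=\min\Bigl\{\,r/\beta^3,\ \min_{(z,s)\text{ open}}\bigl(\dist(v,z)+\beta^4s/2\bigr)\Bigr\}.
\]
This function is $1$-Lipschitz and at least $\beta^4$. Let $\rho(v)$ be the power of two with
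\[
\beta^4\rho(v)\leq\sigma(v)<2\beta^4\rho(v).
\]
Then $1\leq\rho(v)\leq r/\beta^7$. The pair $(v,\rho(v))$ is not open, as otherwise $\sigma(v)\leq\beta^4\rho(v)/2$. Let $g_v$ be its $K$-cone.

For each power of two $s$, take a maximal subset of $\{v:\rho(v)=s\}$ with pairwise distances more than $s$. Let $Y$ be the union of these sets. Every vertex $v$ has some $y_v\in Y$ with $\dist(v,y_v)\leq\rho(y_v)$, where we take $y_v=v$ for $v\in Y$. Distinct $y,y'\in Y$ are \emph{linked} if $\dist(y,y')\leq2\beta(\rho(y)+\rho(y'))$. In that case $|\sigma(y)-\sigma(y')|\leq2\beta^{-3}(\sigma(y)+\sigma(y'))$, so $\sigma(y)$ and $\sigma(y')$ are within a factor two. It follows that
\begin{equation}\label{eq:linked}
\rho(y')\leq2\rho(y)\qquad\text{and}\qquad\dist(y,y')\leq6\beta\min\{\rho(y),\rho(y')\}.
\end{equation}
The links form a graph on $Y$, which has maximum degree at most $144b\beta$ by \eqref{eq:linked} and Lemma~\ref{lem:packing}. This graph is connected, because $y_u$ and $y_v$ are equal or linked for each edge $uv$ of $G$.

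The sweep will only remember sets of the following kind. A set $X\subseteq Y$ is \emph{light} if
\begin{itemize}
\item[(L1)] $|X|\leq\beta^6$ and $X\subseteq B(x,\beta r/2)$;
\item[(L2)] $\rho(y)\geq r/(\beta^7Q)$ for all $y\in X$;
\item[(L3)] for each power of two $s\leq r/\beta^8$, there are no $4k+1$ elements $y\in X$ with $\rho(y)\leq s$ whose pairwise distances exceed $\beta^6s$.
\end{itemize}
A \emph{schedule} assigns to each $y\in Y$ a non-negative integer multiple $F(y)$ of $\rho(y)$ such that
\begin{itemize}
\item[(S1)] $|F(y)-F(y')|\leq\beta^2\min\{\rho(y),\rho(y')\}$ whenever $y$ and $y'$ are linked;
\item[(S2)] $F(y)\leq2br$ for all $y\in Y\cap B(x,2r)$;
\item[(S3)] the set $Y_t=\{y\in Y:F(y)\leq t<F(y)+\beta^3\rho(y)\}$ is light for each integer $0\leq t<9br$.
\end{itemize}

\begin{lemma}\label{lem:glue}
Given a schedule, a $\beta^7K$-cone for $(x,r)$ can be computed in polynomial time.
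\end{lemma}
\begin{proof}
Define
\[
f(v)=\min\{F(y)+4\beta^2g_y(v):y\in Y,\ \dist(v,y)\leq2\beta\rho(y)\}.
\]
Let $y$ attain the minimum for $v$. Then $y$ and $y_v$ are equal or linked, so (S1) and \eqref{eq:linked} give
\begin{equation}\label{eq:min}
f(v)\leq F(y_v)+4\beta^2\rho(y_v)\leq F(y)+9\beta^2\rho(y).
\end{equation}
Hence $g_y(v)<3\rho(y)$, and therefore $\dist(v,y)\leq\beta\rho(y)$. In particular, $y$ takes part in the minimum for every neighbour of $v$. So $f$ is $4\beta^2K$-Lipschitz.

Suppose that $f(v)=t<9br$. By \eqref{eq:min} we have $y\in Y_t$, and so $v\in B(x,\beta r)$ by (L1). Moreover, $t$ and $y$ determine the value $g_y(v)<3\rho(y)$. Thus $f$ takes the value $t$ at most $|Y_t|K\leq\beta^6K$ times. Finally, for $v\in B(x,r)$, (S2) and the first inequality of \eqref{eq:min} give $f(v)\leq3br$. Hence $\min\{3r,\lfloor f/(3b)\rfloor\}$ is a $\beta^7K$-cone.
\end{proof}

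\begin{lemma}\label{lem:dp}
In time $2^{b^{O(1)}}(nQ^k)^{O(1)}$ we can find a schedule or decide that there is none.
\end{lemma}
\begin{proof}
We first list the light sets. Order a light set as $y_1,\dots,y_m$ with $\rho$ non-decreasing. For $i\geq2$, let $d_i\leq\beta r$ be the distance from $y_i$ to the nearest earlier element. Let $a_i$ be the number of powers of two $s$ with
\[
\rho(y_i)\leq s\leq r/\beta^8\qquad\text{and}\qquad s<d_i/\beta^6.
\]
The number $2^{a_i}\rho(y_i)$ violates one of the two upper bounds, so $d_i\leq\beta^92^{a_i}\rho(y_i)$. By (L3), each $s$ is counted by at most $4k$ indices. By (L2), at most $\log Q$ values of $s$ are counted at all. Hence $\sum_ia_i\leq4k\log Q$.

To specify the set, we give $m$ and $y_1$, and for each $i\geq2$ we give $\rho(y_i)$, $a_i$ and the index of the nearest earlier element. By Lemma~\ref{lem:packing}, this leaves at most $8b\beta^92^{a_i}$ options for $y_i$. So there are at most
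\[
n(\beta\log 2n)^{O(\beta^6)}Q^{4k}\leq2^{b^{O(1)}}n^2Q^{4k}
\]
candidates, where we used $(\log 2n)^c\leq c^{O(c)}n$ for $c\geq2$. We generate them all and keep the light ones.

A \emph{state} at time $t\in\{-1,0,\dots,9br-1\}$ partitions $Y$ into \emph{waiting}, \emph{active} and \emph{finished} elements. It also gives each active $y$ a multiple $F(y)$ of $\rho(y)$ with $F(y)\leq t<F(y)+\beta^3\rho(y)$. We require that
\begin{itemize}
\item the active set is light, and no waiting element is linked to a finished one;
\item if an active $y$ is linked to a waiting $y'$, then $t<F(y)+\beta^2\min\{\rho(y),\rho(y')\}$;
\item if $t\geq2br$, then no element of $Y\cap B(x,2r)$ is waiting.
\end{itemize}
Deleting a light set from the graph of links leaves $b^{O(1)}$ components, each of which is entirely waiting or entirely finished. There are $\beta^3$ options for each value $F(y)$. So each light set gives $2^{b^{O(1)}}$ states per time step.

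In a \emph{transition} from time $t-1$ to time $t$, some waiting elements become active with value $t$, the active elements with $F(y)+\beta^3\rho(y)=t$ become finished, and nothing else changes. We search for a sequence of transitions from the state at time $-1$ in which all elements are waiting to any state at time $9br-1$.

Every schedule gives such a sequence. Conversely, given a sequence, we set $F(y)=9br$ for the elements that are still waiting at its end. The three requirements on states then imply (S3), (S1) and (S2), respectively.
\end{proof}

A round consists of applying Lemma~\ref{lem:dp} to every open pair, followed by Lemma~\ref{lem:glue} whenever a schedule is found.

\subsection{Few rounds suffice}
Suppose that $G$ has a layout $\pi$ of bandwidth at most $b$. It is used only in the analysis. For $q\in\Z$, let $W_q=\{v:q\leq\pi(v)<q+b\}$. No edge jumps over these $b$ positions, so
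\begin{equation}\label{eq:cross}
\text{a connected set $C$ with $\min\pi(C)<q+b$ and $\max\pi(C)\geq q$ meets $W_q$.}
\end{equation}
For a pair $(x,r)$, define
\[
\rank(x,r)=\max_{q\in\Z}|W_q\cap B(x,\beta r)|\qquad\text{and}\qquad
\Phi(x,r)=\frac{\rank(x,r)}{k}+\frac{\log r}{\log Q}.
\]
The rank lies between $1$ and $b$, so $0<\Phi\leq2p$.

\begin{lemma}\label{lem:rounds}
After $j$ rounds, no pair with $\Phi\leq j$ is open.
\end{lemma}
\begin{proof}
The case $j=0$ is vacuous. Let $(x,r)$ be open at the start of round $j\geq1$, with $\Phi(x,r)\leq j$. We show that it has a schedule.

Let $Z$ be the component containing $x$ of the subgraph induced by the vertices $v$ with $|\pi(v)-\pi(x)|<10br$. It has fewer than $20br$ vertices, so it lies in $B(x,20br)$. Set $\phi(v)=|\pi(v)-\pi(x)|$ on $Z$ and $\phi(v)=10br$ elsewhere. Then $\phi$ is $b$-Lipschitz and takes each value below $10br$ at most twice. Let
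\[
\psi(v)=\min\{\phi(u):u\in B(v,\sigma(v)/2)\}.
\]
For an edge $vv'$, every vertex of $B(v,\sigma(v)/2)$ is within distance two of $B(v',\sigma(v')/2)$. So $\psi$ is $2b$-Lipschitz. Let $F(y)$ be $\psi(y)$ rounded up to a multiple of $\rho(y)$.

Condition (S1) follows from \eqref{eq:linked}, as $12b\beta+2\leq\beta^2$. Condition (S2) holds because $\psi\leq\phi\leq2br$ on $B(x,2r)$ and $\rho(y)$ divides $r$. It remains to show that $Y_t$ is light for $0\leq t<9br$.

\emph{Condition (L1).} Let $y\in Y_t$. Then $\psi(y)\leq t<\psi(y)+(\beta^3+1)\rho(y)$. So the number of vertices in $B(y,\sigma(y)/2)$ with $\phi\leq t$ is between $1$ and $2(\beta^3+1)\rho(y)$. Since $\sigma(y)<n$, this ball has at least $\beta^4\rho(y)/2$ vertices, and so it also contains a vertex with $\phi>t$. As the ball is connected, there is a vertex
\[
u_y\in B(y,\sigma(y)/2)\qquad\text{with}\qquad t-b<\phi(u_y)\leq t.
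\]
This vertex lies in $Z$, so $\dist(x,y)\leq20br+r\leq\beta r/2$.

There are at most $2b$ options for $u_y$. Given $u_y=u$, we have $\frac23\sigma(u)\leq\sigma(y)\leq2\sigma(u)$, which leaves at most three options for $\rho(y)$. For each of these, Lemma~\ref{lem:packing} leaves at most $8b\beta^4$ options for $y$. Hence $|Y_t|\leq48b^2\beta^4\leq\beta^6$.

\emph{Condition (L2).} Let $y\in Y_t$. If $\sigma(y)=r/\beta^3$, then $\rho(y)=r/\beta^7$ and we are done. Otherwise $\sigma(y)=\dist(y,z)+\beta^4s'/2$ for an open pair $(z,s')$. Then $s'\leq r$ and
\[
B(z,\beta s')\subseteq B(y,\sigma(y))\subseteq B(x,\beta r).
\]
So both summands of $\Phi(z,s')$ are at most the corresponding summands of $\Phi(x,r)$. By induction, $\Phi(z,s')>j-1\geq\Phi(x,r)-1$. Therefore $s'>r/Q$ and $\rank(z,s')>\rank(x,r)-k$. The first inequality gives $\rho(y)\geq s'/2>r/(2Q)$, which proves (L2). The second gives an integer $q_y$ such that $W_{q_y}$ meets $B(y,\sigma(y))$ and
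\begin{equation}\label{eq:heavy}
|W_{q_y}\cap B(y,\sigma(y))|>\rank(x,r)-k.
\end{equation}

\emph{Condition (L3).} Suppose that $4k+1$ elements of $Y_t$ violate it for some $s\leq r/\beta^8$. Each of them has $\sigma(y)<2\beta^4s<r/\beta^3$, so $q_y$ is defined. Each $\pi(u_y)$ is within $b$ of $\pi(x)+t$ or of $\pi(x)-t$. We keep $2k+1$ elements for which this is the same point $c$. They satisfy
\[
|q_y-c|\leq \tfrac32b\,\sigma(y)+2b\leq\beta^5s .
\]
The balls $C_y=B(y,\beta^6s/2)$ around these elements are pairwise disjoint, and we have $B(y,\sigma(y))\subseteq C_y\subseteq B(x,\beta r)$. As $\beta^6s<n$, each has at least $\beta^6s/2$ vertices. So each has a vertex whose position is outside $[c-\beta^5s,c+\beta^5s]$.

At least $k+1$ of the balls have such a vertex on the same side. Among these, choose $y$ with $q_y$ largest if that side is the right, and smallest if it is the left. By \eqref{eq:cross}, the other $k$ balls all meet $W_{q_y}$. Together with \eqref{eq:heavy}, this gives $|W_{q_y}\cap B(x,\beta r)|>\rank(x,r)$, a contradiction.
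\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We run $2p$ rounds and inspect any pair $(x,r)$ with $r\geq n$. If it is still open, then $\bw(G)>b$ by Lemma~\ref{lem:rounds}. Otherwise it has a $\beta^{8+14p}$-cone by Lemma~\ref{lem:glue}, and we obtain a layout of bandwidth $b^{O(p)}$. There are $O(n\log 2n)$ pairs and $Q^k\leq2^{O(b)}n^{1+b/p^2}$, so the running time follows from Lemma~\ref{lem:dp}.
\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}
Fix integers $k\geq2$ and $p\geq1$, and set $K=2^p$. Let $H$ be a graph on $m$ vertices, where $m$ is large in terms of $k$ and $p$. We construct a tree $T$ on $2^{O(pm/k)}$ vertices. Its bandwidth will be $O(kp)$ if $H$ is $3$-colourable, and more than $K$ otherwise. Implied constants are absolute unless a subscript says otherwise.

The building block is a spider whose legs are divided into labelled cells. A colouring of $H$ tells us how to shift the legs so that overlapping cells agree. Without a colouring, different labels overlap in \emph{every} moderately long part of a long interval. Each label carries smaller spiders of its own size. Spiders of equal size can take turns, whereas spiders of very different sizes are forced on top of each other. In this way the number of overlapping cells doubles at each level.

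\subsection{A system of words that can be shifted}
Words in $\{0,1,*\}^L$ are \emph{compatible} if there is no coordinate in which one of them has a $0$ and another has a $1$. The next lemma uses a standard Sidon-type encoding.

\begin{lemma}\label{lem:words}
There are integers $N=2^{\Theta(m/k)}$ and $L=m^{O(1)}$, and words $w_i(y)\in\{0,1,*\}^L$ for $0\leq i\leq k$ and $y\in\Z_N$, computable in time $N^{O(1)}$, such that:
\begin{itemize}
\item if $H$ is $3$-colourable, then there are $x_0,\dots,x_k$ such that $w_0(x_0+t),\dots,w_k(x_k+t)$ are compatible for every $t\in\Z_N$;
\item otherwise, there are no $y_0,\dots,y_k$ for which $w_0(y_0),\dots,w_k(y_k)$ are compatible.
\end{itemize}
\end{lemma}
\begin{proof}
Let $d=\lceil m/(k\lfloor\log_3m\rfloor)\rceil$. Partition $V(H)$ into sets $V_{i,h}$ of size at most $\log_3m$, for $i\in[k]$ and $h\in[d]$. An integer $a\in A=\{0,\dots,m-1\}$ encodes a map $V_{i,h}\to\{0,1,2\}$ by its last ternary digits, and every such map arises. Choose distinct primes $q_1,\dots,q_d$ between $m^3$ and $2m^3$, and let $N$ be their product.

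Put $e_i(a)=a(1+2mi)$ for $i\in[k]$ and $a\in A$. These numbers lie in $[0,m^3/2)$. For $i\neq j$, the integer
\[
e_i(a)-e_j(a')=(a-a')+2m(ia-ja')
\]
determines $a-a'$ and $ia-ja'$, and hence both $a$ and $a'$. So its residue modulo any $q_h$ does too. Likewise, the residue of $e_i(a)$ determines $a$.

We subject $(y_0,\dots,y_k)\in\Z_N^{k+1}$ to the following tests.
\begin{itemize}
\item For each $i\in[k]$ and $h\in[d]$, we test that $y_i-y_0\equiv e_i(a_{i,h})\pmod{q_h}$ for some $a_{i,h}\in A$.
\item For each edge of $H$, with ends in $V_{i,h}$ and $V_{j,h'}$, we test that the ends have different colours. We decode $a_{i,h}$ and $a_{j,h'}$ from the residues of $y_i-y_j$ if $i\neq j$, and from those of $y_i-y_0$ if $i=j$. The test also fails if decoding is impossible.
\end{itemize}
A tuple that passes all tests encodes a proper $3$-colouring. Conversely, a proper $3$-colouring gives such a tuple by the Chinese remainder theorem. Adding $t$ to all entries does not affect any test.

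Each test depends on only two entries, say $y_i$ and $y_{i'}$, and only on their residues modulo a divisor $q\leq4m^6$ of $N$. We create one coordinate for each test and each pair $(c,c')$ of residues on which it fails. In this coordinate, $w_i(y)$ has a $0$ if $y\equiv c\pmod q$, and $w_{i'}(y)$ has a $1$ if $y\equiv c'\pmod q$. All other entries are $*$. Now $w_0(y_0),\dots,w_k(y_k)$ are compatible exactly when all tests are passed.
\end{proof}

By appending stars, we may assume that $L\geq4$ and $L\equiv1\pmod3$.

\subsection{The tree}
We use the set of labels $\Sigma=\{0,1,\mathsf s,\mathsf a,\mathsf b,\mathsf c,\#\}$. Let $c_1\cdots c_L=\mathsf{s\,abc\,abc}\cdots\mathsf{abc}$. Any three cyclically consecutive letters of this word are distinct.

For a positive integer $\mu$, a \emph{short cell} is a path with $3\mu$ edges and a \emph{long cell} is a path with $30K\mu$ edges. A \emph{frame} is a path made of $L$ long and $L$ short cells, which alternate, starting with a long one. It has $\ell\mu$ edges, where $\ell=(30K+3)L$. In the frame \emph{for a word $w$}, the $h$-th long cell has label $c_h$, and the $h$-th short cell is labelled by the $h$-th letter of $w$. A star means that the cell is unlabelled.

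The \emph{spider of unit $\mu$} consists of a centre and $k+2$ paths starting there: the \emph{legs} $0,\dots,k$ and the \emph{guard}. Each of these paths begins with an unlabelled \emph{lead} of $N\ell\mu$ edges. It continues with a \emph{body} of $4KN$ frames, numbered from $0$. Frame $y$ of leg $i$ is the frame for $w_i(y\bmod N)$. All cells of the guard have label $\#$.

We use one unit for each word $u$ over $\Sigma$ of length at most $p$. Set
\[
R=100K^2(k+1)\ell,\qquad P=R^{7^p+1},\qquad\Lambda_j=(NP)^{p-j}.
\]
Since $P$ is polynomial in $m$, we may assume $N\geq P$. Number the words of length $j$ as $\iota(u)=1,\dots,7^j$, and define
\[
\mu_u=\Lambda_jR^{\iota(u)}\qquad\text{and}\qquad\lambda_u=N\ell\mu_u .
\]
The units of distinct words of length $j$ differ by a factor at least $R$, and
\begin{equation}\label{eq:units}
\Lambda_j\leq\mu_u\leq P\Lambda_j/R.
\end{equation}
Moreover, for $|u|<p$ and $a\in\Sigma$, the unit $\mu_u$ is a multiple of $RN\mu_{ua}=100K^2(k+1)\lambda_{ua}$.

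Let $S_u$ be the spider of unit $\mu_u$. If $|u|=p$, let $T_u=S_u$. Otherwise, we obtain $T_u$ from $S_u$ as follows. We split each cell with label $a$ into \emph{segments} of $20K\lambda_{ua}$ edges, numbered from the start of the cell. On leg $i$ we select the segments whose number is $i$ modulo $k+1$, and on the guard we select as on leg $0$. We identify the midpoint of each selected segment with the centre of a new copy of $T_{ua}$. We say that the cell \emph{carries} $T_{ua}$.

Finally, let $T=T_\varnothing$, where $\varnothing$ is the empty word. By downward induction on $|u|$, the tree $T_u$ has $O_{k,p}(\lambda_u)$ vertices. So $T$ has $N^{p+1}m^{O_{k,p}(1)}=2^{O(pm/k)}$ vertices, and it can be constructed in time $2^{O(pm/k)}$.

\begin{lemma}\label{lem:yes}
If $H$ is $3$-colourable, then $\bw(T)\leq3(k+1)(p+1)$.
\end{lemma}
\begin{proof}
By downward induction on $|u|$, we construct a $2$-Lipschitz map from $V(T_u)$ to the integers in $[-6K\lambda_u,6K\lambda_u]$. It sends the centre to $0$ and takes each value at most $(k+1)(p+1-|u|)$ times. The lemma then follows from Observation~\ref{obs:sort}.

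Let $x_0,\dots,x_k\in\{0,\dots,N-1\}$ be as in Lemma~\ref{lem:words}. The guard moves left from $0$ in unit steps. Leg $i$ moves right. Its lead uses steps of size one and two to arrive at $(2N-x_i)\ell\mu_u$, and its body uses unit steps. This maps $S_u$ into the required interval and takes each value at most $k+1$ times. On each attached copy of $T_{ua}$, we use a translate of the map given by induction. The image of the copy lies strictly inside the image of its segment.

If the images of two frames share more than a point, then they coincide, and the frames have numbers $x_i+t$ and $x_j+t$ on legs $i$ and $j$. So labelled cells whose images share more than a point have the same image and the same label. They are split into segments in the same way, and different legs select different segments. Hence the attached copies have pairwise disjoint images, which completes the induction.
\end{proof}

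\subsection{Doubling the overlap}
For the next three lemmas, assume that $H$ is not $3$-colourable. Suppose that $\pi$ is a layout of $T$ of bandwidth at most $K$. The \emph{range} of a path is the real interval between the least and the greatest position of its vertices. A path with $e$ edges has a range of length between $e$ and $Ke$. A path \emph{covers} every subset of its range.

An interval is \emph{ready for $u$} if, in some copy of $S_u$, it is covered by the body of each of the $k+1$ legs, or by both the body of the guard and the body of some leg. Subintervals of a ready interval are ready. Note that a path that runs through an interval need not do so monotonically.

\begin{lemma}\label{lem:ready}
Some interval of length $N\mu_\varnothing$ is ready for $\varnothing$. Moreover, if a cell carrying $T_u$ covers an interval $I$ of length at least $RN\mu_u$, then some subinterval of $I$ of length $N\mu_u$ is ready for $u$.
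\end{lemma}
\begin{proof}
Consider a copy of $S_u$ whose centre has position $c$. Each body starts within $K\lambda_u$ of $c$ and has more than $4K\lambda_u$ vertices. So it covers one of the intervals
\[
[c-2K\lambda_u,\,c-K\lambda_u]\qquad\text{and}\qquad[c+K\lambda_u,\,c+2K\lambda_u].
\]
Fix one that is covered by the body of the guard. Either the body of some leg covers it too, or the bodies of all legs cover the other one. In both cases, one of the two intervals is ready for $u$. Its length is $K\lambda_u\geq N\mu_u$, which proves the first statement.

For the second, the cell has a vertex whose position is within $K$ of the midpoint of $I$. This vertex is at distance at most $20K(k+1)\lambda_u$ in $T$ from the centre of a copy of $T_u$. For that copy, both intervals above lie within $23K^2(k+1)\lambda_u\leq RN\mu_u/2$ of the midpoint of $I$.
\end{proof}

\begin{lemma}\label{lem:conflict}
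If an interval $I$ of length at least $R\mu_u$ is ready for $u$, then some subinterval of length $\mu_u$ is covered by two cells of a copy of $S_u$ that have distinct labels in $\Sigma$.
\end{lemma}
\begin{proof}
Write $\mu=\mu_u$, let $z$ be the midpoint of $I$, and suppose there is no such subinterval. Consider a body that covers $I$. It has a subpath from a position at most $\min I$ to a position at least $\max I$. Pick an edge of this subpath that covers $z$. The subpath continues for at least $4\ell\mu$ edges on both sides of this edge. So the frame containing the edge, which we call the \emph{middle frame}, has three further frames on each side. By the choice of $R$, the ranges of these seven frames lie in $I$.

Suppose first that the bodies of the guard and of a leg cover $I$. Take a long cell in the middle frame of the leg. The midpoint of its range is covered by a cell of the guard. The two ranges then share an interval of length $\mu$, a contradiction.

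So the bodies of all legs cover $I$. From now on we consider only the seven frames on each leg. The \emph{core} of a long cell is its range with length $\mu$ removed at both ends. Cores have length at least $28K\mu$, and cores with distinct labels are disjoint. Sort all cores by their left endpoints, and call a maximal run with the same label a \emph{zone}. All cores of a zone lie to the left of all cores of the next zone.

Consecutive long cells on a leg have distinct labels, and their cores are at distance at most $5K\mu$. No core fits between them, so they belong to adjacent zones. Three consecutive long cells have distinct labels, so a leg never returns to the zone it just left. Thus each leg moves through the zones in one direction, one zone per long cell.

Each middle frame has a long cell whose core is within $4K\mu$ of $z$. Any two of these cores belong to equal or adjacent zones. Starting from this cell, each leg visits at least $3L$ zones in both directions. Let $Z_1,\dots,Z_{L+1}$ be the zones of the long cells in the middle frame of leg $0$ and of the first cell of its next frame. Then every leg visits all of these zones. The labels of $Z_1$ and $Z_2$ are $\mathsf s$ and $\mathsf a$. On any leg, the label $\mathsf s$ marks the start of a frame, and the long cell before it has label $\mathsf c$. It follows that each leg $i$ has a frame, for some word $w_i(y_i)$, whose $h$-th short cell joins long cells in $Z_h$ and $Z_{h+1}$ for all $h\in[L]$.

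By Lemma~\ref{lem:words}, there are legs $i,j$ and a coordinate $h$ in which $w_i(y_i)$ has a $0$ and $w_j(y_j)$ has a $1$. Let $q$ be a point between $Z_h$ and $Z_{h+1}$. The $h$-th short cell in the frame of leg $i$ has one end at a position at most $q+\mu$, and the other at a position at least $q-\mu$. So its range lies in $[q-4K\mu,q+4K\mu]$. On leg $j$, the $h$-th short cell and the two long cells next to it together cover $[q-28K\mu,q+28K\mu]$. These three cells are labelled, and none has label $0$. The range of the short cell on leg $i$ has length at least $3\mu$, so it shares an interval of length $\mu$ with one of their ranges. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:no}
If $H$ is not $3$-colourable, then $\bw(T)>2^p$.
\end{lemma}
\begin{proof}
Suppose that $\pi$ exists. We show that for each $0\leq j\leq p$, some interval of length at least $N\Lambda_j$ is ready for $2^j$ distinct words of length $j$. For $j=0$, this follows from Lemma~\ref{lem:ready}.

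Take such an interval for some $j$, and let $U$ be its set of words. By \eqref{eq:units} and $N\geq P$, its length is at least $R\mu_u$ for all $u\in U$. We apply Lemma~\ref{lem:conflict} to the words of $U$ in decreasing order of their units, each time passing to the subinterval it provides. This is possible because successive units differ by a factor at least $R$. We end with an interval $I$ of length at least $\Lambda_j$. For each $u\in U$, it is covered by two cells with distinct labels $a,a'$ in a copy of $S_u$. The words $ua$ and $ua'$ form a set $U'$ of $2^{j+1}$ words.

If $j<p$, then these cells carry the trees $T_v$ for $v\in U'$. By \eqref{eq:units}, we have $\Lambda_j=NP\Lambda_{j+1}\geq RN\mu_v$ for all such $v$. So we can apply Lemma~\ref{lem:ready} to the words of $U'$, again in decreasing order of their units. This gives an interval of length at least $N\Lambda_{j+1}$ that is ready for all of them, and completes the induction.

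For $j=p$, the interval $I$ is covered by $2^{p+1}=2K$ distinct cells, which are edge-disjoint. So at least $2K$ edges cover a common non-integer point. The ends of these edges occupy at most $2K$ positions. This is impossible, since a forest on at most $2K$ vertices has fewer than $2K$ edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\eps>0$ be small and $p\leq\sqrt{\eps b}$. Set $k=\lfloor b/(3p+3)\rfloor-1$, so that $k\geq b/(12p)\geq2$. By Lemmas~\ref{lem:yes} and~\ref{lem:no}, we have $\bw(T)\leq b$ if $H$ is $3$-colourable, and $\bw(T)>2^p$ otherwise. Both the size of $T$ and the time to construct it are $2^{O(p^2m/b)}$, and $p^2/b\leq\eps$. So an algorithm as in the statement would decide $3$-colourability in time $2^{O(\eps m)}$ for all large $m$. The implied constant is absolute, so for small enough $\eps$ this contradicts Theorem~\ref{thm:eth}.
\end{proof}

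\section{Proof of Corollary~\ref{cor}}
\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{thm:upper} to the bounds $b'=2,3,\dots$, with $p=\lceil\sqrt{b'}\rceil$, until it returns a layout. This happens for some $b'\leq b$. Each call takes time $2^{O((b')^c)}n^{O(1)}$ for an absolute constant $c$, which proves the deterministic statement.

To obtain polynomial time, stop as soon as $(b')^c>\log n$. If no layout has been found by then, we have $b\geq b'$, and so $\log n<b^c$. In that case Feige's algorithm~\cite{Feige} returns, with probability at least $1/2$, a layout of bandwidth $b(\log n)^{O(1)}=b^{O(1)}$.

Now suppose that an algorithm achieves bandwidth $2^{o(\sqrt b)}$ in time $f(b)n^d$ on trees of bandwidth at most $b$, where $d\geq2$. Fix a large $b$ and let $p=\lfloor\sqrt{\eps b/d}\rfloor$. Then $p\geq\log b$, and the guarantee of the algorithm is at most $2^p$. Run it for $f(b)n^d$ steps, and accept if it returns a layout of bandwidth at most $2^p$. This contradicts Theorem~\ref{thm:lower}.
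\end{proof}

\section{Conclusion}
We have shown that, under ETH, the best bandwidth that an FPT algorithm can guarantee is $2^{b^{1/2+o(1)}}$, for trees and for general graphs alike. We end with two consequences and some open questions.

\paragraph*{Width and spread of path decompositions.}
Suppose that a graph has a path decomposition of width $w\geq1$ and spread $s\geq2$. By Observation~\ref{obs:spread} and Corollary~\ref{cor}, one of spread two and width $2^{O(\sqrt{ws}\log(ws))}$ can be found in randomised polynomial time. Under ETH, already for $s=2$, no FPT algorithm finds one whose width and spread are both $2^{o(\sqrt w)}$. So the polynomial guarantees of~\cite{Wood,BGNR} for tree decompositions have no algorithmic analogue for path decompositions.

\paragraph*{Obstructions.}
Suppose that a parameter $\theta$ of trees can be computed in polynomial time, and that $\theta(T)\leq\bw(T)\leq g(\theta(T))$ for all trees $T$, where $g$ is non-decreasing. Under ETH, Theorem~\ref{thm:lower} rules out $g(b)=2^{o(\sqrt b)}$. Thus obstructions that can be detected in polynomial time cannot describe bandwidth up to a polynomial.

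\paragraph*{Tighter bounds and weaker assumptions.}
We leave three questions open.
\begin{itemize}
\item Is the factor $\log b$ in the exponent of Corollary~\ref{cor} needed? It arises because a round of the algorithm loses a factor $b^{O(1)}$, while a level of the reduction gains only a factor two.
\item Can the polynomial-time algorithm be made deterministic? Randomness enters only through~\cite{Feige}, in the case $\log n\leq b^{O(1)}$.
\item Does $\mathrm{FPT}\neq\mathrm{W}[1]$ suffice for a negative answer to Problem~\ref{prob}?
\end{itemize}

\end{document}
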